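\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\CSymp}{\overline{\Symp}}
\newcommand{\CHam}{\overline{\Ham}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

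\title[Symplectic homeomorphisms of Weinstein domains]{Spaces of symplectic homeomorphisms of Weinstein domains in dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D35, 57S05.}

\begin{abstract}
We compare the symplectomorphism group of a $4$-dimensional Weinstein domain with its $C^0$-closure, the group of symplectic homeomorphisms. We show that the symplectomorphisms keeping every Lagrangian cocore inside its own Weinstein neighborhood form a weakly contractible space. Combining this with the microfibration method of Fern\'andez, Mart\'inez-Aguinaga and Presas, we prove that, for every such domain, the inclusion of the smooth group into its closure has a left inverse in the weak homotopy category.

In particular, the inclusion is injective on all homotopy groups. This settles the injectivity question for $C^0$ symplectic mapping class groups for all Weinstein domains in dimension $4$. The Hamiltonian group is $C^0$-open and $C^0$-closed, and the connected components of the group of symplectic homeomorphisms correspond bijectively to the smooth symplectic mapping classes. We also show that every compact family of compactly supported symplectomorphisms of the cotangent bundle of a closed orientable surface of positive genus becomes null-homotopic in a finite cover.
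\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

By the Eliashberg--Gromov theorem \cite{El}, a diffeomorphism that is a uniform limit of symplectomorphisms is itself symplectic. It is natural to ask whether the \emph{topology} of the symplectomorphism group is equally rigid. For a compact symplectic manifold $W$, let $\Symp(W)$ be the group of symplectomorphisms that are the identity near the boundary, and let $\CSymp(W)$ be its closure in the homeomorphism group. Elements of the closure are called \emph{symplectic homeomorphisms}. Consider the inclusion
\[
j:\Symp(W)\longrightarrow\CSymp(W),
\]
where the source has the $C^\infty$ topology and the target has the $C^0$ topology.

\begin{quote}
\emph{Is the identity component of $\Symp(W)$ closed in the $C^0$ topology? Is $j$ injective on $\pi_0$, and on the higher homotopy groups?}
\end{quote}

The injectivity question on $\pi_0$ is raised by Jannaud \cite{J1}. It complements the $C^0$ flux conjecture \cite{LMP,Bu}, which concerns the closure of the Hamiltonian group \emph{inside} the identity component.

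Beyond surfaces, the answers known to us concern particular mapping classes or particular manifolds. Using barcodes, Jannaud \cite{J1,J2} proved that, under Floer-theoretic hypotheses, powers of Dehn twists in Liouville domains and free groups generated by such twists survive in $\pi_0\CSymp$. Using holomorphic foliations and inflation, Atallah, Mak and Wu \cite{AMW} proved that the Hamiltonian group is a $C^0$-connected component for all but a few positive rational surfaces. The group $\Symp(W)$ has been computed for a short list of Weinstein $4$-manifolds, for instance in \cite{Gr,Se,We,Ev,Wu}. For a general one it is not known, and neither is a set of invariants detecting all its mapping classes.

In this article we answer both questions affirmatively for \emph{every} Weinstein domain of dimension $4$, and so for every Stein domain of complex dimension $2$. The proof requires no knowledge of the mapping class group.

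Our strategy comes from the work of Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} on families of tight contact structures. They cut a contact $3$-manifold along disks into pieces with contractible contactomorphism groups. To control the disks in families, they introduce an \emph{embedding microfibration method}, a parametric form of a technique of Colin \cite{Co}. It compares a class of special embeddings with a larger class using only two facts: the special ones are dense, and the comparison is understood in a neighborhood of each embedding. Here the special objects are the smooth symplectomorphisms and the general ones are the symplectic homeomorphisms. Lagrangian cocores take the place of convex disks, and the local input comes from theorems of Gromov \cite{Gr} and Eliashberg--Polterovich \cite{EP}.

\subsection{Spaces of Lagrangian cocores}

From now on, $W$ is a connected $4$-dimensional Weinstein domain and $\hW$ is its completion. The cocores of the $2$-handles of $W$ extend to disjoint, properly embedded Lagrangian planes in $\hW$, whose complement is subcritical. We call such a union $L=L_1\sqcup\dots\sqcup L_m$ a \emph{cocore system}. A \emph{standard neighborhood} of $L_i$ is a Weinstein neighborhood that is star-shaped in each cotangent fiber. Precise definitions are given in Section \ref{sub:cocores}.

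Let $\Emb(L,\hW)$ be the space of Lagrangian embeddings of $L$ that agree with the inclusion outside a compact set. The following result drives the rest of the article.

\begin{theorem}\label{thm:cocores}
Let $L\subseteq\hW$ be a cocore system.
\begin{itemize}
\item[(i)] The restriction map $\Symp_c(\hW)\to\Emb(L,\hW)$ is a weak homotopy equivalence onto a union of path components.
\item[(ii)] Let $N=(N_1,\dots,N_m)$ be pairwise disjoint standard neighborhoods of $L_1,\dots,L_m$. Then
\[
\cU(N):=\{\varphi\in\Symp_c(\hW):\varphi(L_i)\subseteq N_i\text{ for all }i\}
\]
is weakly contractible.
\end{itemize}
\end{theorem}

The point of (ii) is that the condition defining $\cU(N)$ involves no derivatives.

\subsection{$C^0$-rigidity of the symplectomorphism group}

\subsubsection{Homotopy groups}
Our main result is the following.

\begin{theorem}\label{thm:main}
The inclusion $j:\Symp(W)\to\CSymp(W)$ has a left inverse in the weak homotopy category. In particular, $j$ is injective on $\pi_0$, and it is split injective on $\pi_k$ for all $k\geq1$ and on all homology groups.
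\end{theorem}

Fix a Riemannian metric on $W$ and let $d$ be the induced uniform distance between maps. One neighborhood of the identity works for families of all dimensions:

\begin{theorem}\label{thm:small}
There is $\delta>0$ with the following property. If $K$ is a finite CW complex and $\varphi:K\to\Symp(W)$ satisfies $d(\varphi_t,\Id)<\delta$ for all $t\in K$, then $\varphi$ is homotopic in $\Symp(W)$ to the constant map $\Id$.
\end{theorem}

\begin{remark}
The smooth analogues of both theorems fail already for the $4$-ball. Its diffeomorphism group relative to the boundary has non-trivial homotopy groups \cite{Wa}, and every compact family can be rescaled to be $C^0$-small.
\end{remark}

\subsubsection{Mapping class groups}
Let $\Ham(W)$ be the group generated by Hamiltonians with compact support in $\Int W$, and let $\CHam(W)$ be its $C^0$-closure.

\begin{corollary}\label{cor:components}
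The following statements hold.
\begin{itemize}
\item[(i)] $\Ham(W)$ is the identity component of $\Symp(W)$. It is both open and closed in $\Symp(W)$ for the $C^0$ topology.
\item[(ii)] The quotient map $\Symp(W)\to\pi_0\Symp(W)$ extends to a locally constant homomorphism $\rho:\CSymp(W)\to\pi_0\Symp(W)$.
\item[(iii)] The kernel of $\rho$ is $\CHam(W)$, and it is the connected component of the identity in $\CSymp(W)$. Hence
\[
\CSymp(W)/\CHam(W)\cong\pi_0\Symp(W).
\]
\end{itemize}
\end{corollary}

Thus every symplectic homeomorphism of $W$ has a well-defined smooth symplectic mapping class. This gives a finiteness statement.

\begin{corollary}\label{cor:finite}
For every $C>0$, only finitely many classes in $\pi_0\Symp(W)$ have a representative with $\|d\varphi\|\leq C$ everywhere.
\end{corollary}

\subsubsection{Closed manifolds}
For closed manifolds we obtain a partial result.

\begin{corollary}\label{cor:closed}
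Let $M$ be a closed symplectic $4$-manifold, and let $\psi\in\Symp(M)$ be a $C^0$-limit of elements of the identity component. Then the class of $\psi$ in $\pi_0\Symp(M)$ commutes with the class of every symplectomorphism supported in the interior of a Weinstein domain $W\subseteq M$.
\end{corollary}

\begin{remark}
We do not prove that the identity component is $C^0$-closed for an arbitrary closed $4$-manifold. Also, the null-homotopies in Theorem \ref{thm:small} need not be $C^0$-small. So we do not prove that $\Symp(W)$ is $C^0$-locally path-connected, nor that $\CHam(W)$ is path-connected.
\end{remark}

\subsection{Cotangent bundles of surfaces}

Let $\Sigma$ be a closed orientable surface of positive genus. The group $\Symp_c(T^*\Sigma)$ is weakly contractible for the torus, by a theorem of Wendl \cite{We}. To our knowledge, its homotopy type is unknown in higher genus. For each finite covering $\Sigma'\to\Sigma$ there is a lifting homomorphism $\Symp_c(T^*\Sigma)\to\Symp_c(T^*\Sigma')$, and Theorem \ref{thm:cocores} shows that contractibility holds virtually.

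\begin{theorem}\label{thm:virtual}
Let $K$ be a finite CW complex and $\varphi:K\to\Symp_c(T^*\Sigma)$ a map. There is a finite covering $\Sigma'\to\Sigma$ such that the lift of $\varphi$ is homotopic to the constant map $\Id$ in $\Symp_c(T^*\Sigma')$. In particular, every compactly supported symplectomorphism of $T^*\Sigma$ becomes Hamiltonian in a finite cover.
\end{theorem}

\subsection{Outline}

Sections \ref{sec:basics}, \ref{sec:gromov} and \ref{sec:EP} are preparatory. They treat, in this order, cocores and restriction fibrations, subcritical manifolds, and Lagrangian planes in $\R^4$. Section \ref{sec:micro} states the microfibration method in the form we need. Theorem \ref{thm:cocores} is proved in Section \ref{sec:cocores}. Section \ref{sec:homeo} contains the proofs of Theorems \ref{thm:main} and \ref{thm:small} and of their corollaries, and Section \ref{sec:cotangent} that of Theorem \ref{thm:virtual}.

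\medskip
\noindent\textbf{Notation and conventions.}
For a symplectic manifold $Y$ without boundary, $\Symp_c(Y)$ is the group of compactly supported symplectomorphisms. It carries the direct limit of the $C^\infty$ topologies over the possible supports, so a compact family always has a common compact support. Spaces of embeddings that are standard outside a compact set are topologized in the same way. We set $\Symp(W)=\Symp_c(\Int W)$. Elements of $\CSymp(W)$ fix $\partial W$ pointwise, and we extend them to $\hW$ by the identity. The uniform topology makes $\CSymp(W)$ a topological group.

Weakly contractible spaces are non-empty. As usual, compact families of smooth maps may be taken smooth in the parameters when computing homotopy groups or lifting homotopies.

\section{Basics in Weinstein $4$-manifolds}\label{sec:basics}

Our reference for Weinstein structures is \cite{CE}.

\subsection{Cocore systems}\label{sub:cocores}

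By a \emph{complete planar surface} we mean the completion of a compact connected Liouville surface of genus zero.

\begin{definition}
A \emph{cocore system} in $\hW$ is a finite union $L=L_1\sqcup\dots\sqcup L_m$, $m\geq0$, of pairwise disjoint, properly embedded Lagrangian planes such that $\hW\setminus L$ is symplectomorphic to $F\times\C$ for a complete planar surface $F$.

An open set $N_i\supseteq L_i$ is a \emph{standard neighborhood} if it is symplectomorphic, by a map restricting to the identity on $L_i$, to an open neighborhood of the zero section in $T^*L_i$ that is invariant under $(q,p)\mapsto(q,sp)$ for all $s\in[0,1]$.
\end{definition}

\begin{lemma}\label{lem:system}
The manifold $\hW$ contains a cocore system. If the critical points of index $2$ of the Weinstein Morse function lie on one level, above all other critical points, then their unstable manifolds form a cocore system.
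\end{lemma}

\begin{proof}
Weinstein homotopic domains have symplectomorphic completions, and a Weinstein homotopy orders the critical points as in the second sentence \cite[Chapters 11 and 12]{CE}. So it suffices to prove that sentence.

Let $V\subseteq W$ be a regular sublevel set containing exactly the critical points of index $0$ and $1$. The unstable manifolds of the index $2$ points are coisotropic and $2$-dimensional, hence Lagrangian. No critical point lies above them, so they are disjoint, properly embedded planes in $\hW$. A point lies outside their union $L$ if and only if its backward Liouville trajectory enters $V$. Therefore $\hW\setminus L$ is the completion of $V$.

The domain $V$ is connected. After cancelling superfluous $0$-handles, it is a ball with $k$ one-handles attached. Contact isotopies of $\NS^3$ act transitively on configurations of $2k$ framed points, so the Weinstein homotopy class of $V$ depends only on $k$; compare \cite[Chapter 16]{CE}. The product of a disk with a planar Liouville surface with $k+1$ boundary components has such a handle decomposition. Hence the completion of $V$ is symplectomorphic to $F\times\C$.
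\end{proof}

\begin{lemma}\label{lem:liouville}
The inclusion $\Symp(W)\to\Symp_c(\hW)$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
The Liouville flow $\Phi^s$ is conformally symplectic. For $s\geq0$, the conjugation $\varphi\mapsto\Phi^{-s}\varphi\,\Phi^{s}$ preserves both groups. For large $s$, it moves any given compact family into $\Symp(W)$.
\end{proof}

\subsection{Fibrations in symplectic topology}

Let $(Y,\omega)$ be a symplectic $4$-manifold without boundary. Let $S\subseteq Y$ be a finite disjoint union of properly embedded planes, each of them Lagrangian or symplectic. Write $\Emb(S,Y)$ for the space of embeddings $e:S\to Y$ that satisfy $e^*\omega=\omega|_S$ and agree with the inclusion outside a compact set.

The next lemma is standard. We include the argument in order to keep track of supports.

\begin{lemma}\label{lem:fibration}
The restriction map $\Symp_c(Y)\to\Emb(S,Y)$ is a fibration. The inclusion of $\Symp_c(Y\setminus S)$ into the fiber over the inclusion of $S$ is a weak homotopy equivalence.
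\end{lemma}

\begin{proof}
Let $e_s$ be a path in $\Emb(S,Y)$. Since $e_s^*\omega$ is constant, $e_s^*(\iota_{\dot e_s}\omega)$ is a closed, compactly supported $1$-form on $S$. As $H^1_c(\R^2)=0$, it has a unique compactly supported primitive. Using a tubular neighborhood and a cutoff, extend this primitive to a compactly supported function $H_s$ on $Y$ with $dH_s=\iota_{\dot e_s}\omega$ at all points of $e_s(S)$. The flow of $H_s$ carries $e_0$ to $e_s$. The construction works with parameters, which proves the first claim.

Now let $\varphi_t$, $t\in\D^n$, be a family in $\Symp_c(Y)$ fixing $S$ pointwise. Suppose that $\varphi_t$ is the identity on a common neighborhood of $S$ for $t\in\partial\D^n$. We must deform the family within the fiber, relative to $\partial\D^n$, until all its members are the identity near $S$.

The differential of $\varphi_t$ along $S$ is a compactly supported section of the bundle of groups
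\[
A_x=\{a\in\operatorname{Sp}(T_xY):a|_{T_xS}=\Id\},\qquad x\in S.
\]
On a Lagrangian component $A_x$ is a vector space. On a symplectic component it is $\operatorname{SL}(2,\R)\simeq\NS^1$. In both cases the space of compactly supported sections over a plane, $\Omega^2A_x$, is weakly contractible. So there is a homotopy $a_{t,s}$ from $d\varphi_t|_S$ to the identity, which is trivial for $t\in\partial\D^n$.

Choose germs of diffeomorphisms $g_{t,s}$ along $S$ that fix $S$ pointwise and have differential $a_{t,s}$ there. We require that $g_{t,0}=\varphi_t$, that $g_{t,1}=\Id$, and that $g_{t,s}=\Id$ for $t\in\partial\D^n$ and over the complement of a compact subset of $S$. This is possible because the conditions are convex in tubular coordinates. The forms $g_{t,s}^*\omega$ and $\omega$ agree on $TY|_S$. Moser's argument, with the primitive obtained by integrating along the normal rays, therefore makes the germs symplectic without disturbing these requirements.

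The $s$-derivative of $g_{t,s}$ is a symplectic vector field near $S$ that vanishes on $S$. It has a unique Hamiltonian vanishing on $S$, and this function is zero over the complement of a compact subset of $S$. Multiply it by a cutoff equal to $1$ near $S$ and integrate. We obtain $\chi_{t,s}\in\Symp_c(Y)$ with germ $g_{t,s}g_{t,0}^{-1}$ along $S$, equal to the identity when $s=0$ or $t\in\partial\D^n$. Then $\chi_{t,s}\varphi_t$ is the required deformation.
\end{proof}

\section{Gromov's Theorems}\label{sec:gromov}

\subsection{Balls and products of spheres}

We use the following results of Gromov \cite{Gr}; detailed proofs are in \cite[Sections 9.4 and 9.5]{MS}.

\begin{theorem}[Gromov]\label{thm:ball}
If $U\subseteq\R^4$ is open and star-shaped, then $\Symp_c(U)$ is weakly contractible.
\end{theorem}

\begin{theorem}[Gromov]\label{thm:spheres}
Give $X=\NS^2\times\NS^2$ a product symplectic form whose factors have equal area, and let $J$ be a compatible almost complex structure. Through each point of $X$ there is a unique $J$-holomorphic sphere in the class $[\mathrm{pt}\times\NS^2]$. It is embedded and depends smoothly on $J$.
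\end{theorem}

We also use positivity of intersections for $J$-holomorphic curves \cite{MS}, and Smale's theorem that $\Diff_c(\R^2)$ is weakly contractible \cite{Sm}.

\subsection{Subcritical manifolds}

The next theorem is due to Gromov for $F=\C$ and to Evans \cite{Ev} for the cylinder. The general case follows by their method, and we claim no novelty for it.

\begin{theorem}\label{thm:subcritical}
If $F$ is a complete planar surface, then $\Symp_c(F\times\C)$ is weakly contractible.
\end{theorem}

\begin{proof}
Choose distinct points $p_0,p_1,\dots$ in the first factor of $X$ and a point $q$ in the second. Set
\[
U_k=\big(\NS^2\setminus\{p_0,\dots,p_k\}\big)\times\big(\NS^2\setminus\{q\}\big).
\]
Suppose that $F$ has $k+1$ ends. Every compact subset of $F\times\C$ lies in a product $F'\times D'$, where $F'$ is the interior of a large sublevel set of $F$ and $D'$ is an open disk of the same area. Up to scaling the form, $F'\times D'$ is symplectomorphic to $U_k$. So it is enough to show that $\Symp_c(U_k)$ is weakly contractible.

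We argue by induction on $k$. The manifold $U_0$ is a polydisk, and Theorem \ref{thm:ball} applies. For $k\geq1$ we have $U_k=U_{k-1}\setminus S$, where $S=\{p_k\}\times(\NS^2\setminus\{q\})$ is a properly embedded symplectic plane. By Lemma \ref{lem:fibration}, it suffices to prove that $\Emb(S,U_{k-1})$ is weakly contractible.

Put $x=(p_k,q)$ and $Z=X\setminus U_{k-1}$. Let $\cS$ be the space of unparametrized embedded symplectic spheres in $X$ that meet $Z$ only at $x$ and coincide with $\{p_k\}\times\NS^2$ near $x$. Intersection numbers with the components of $Z$ show that they all lie in the class $[\mathrm{pt}\times\NS^2]$. In particular, they all have the same area. By the theorems of Smale and Moser, the area-preserving parametrizations of such a sphere that are standard near $x$ form a weakly contractible space. Hence $\Emb(S,U_{k-1})\to\cS$ is a weak homotopy equivalence.

Let $C_t\in\cS$, $t\in\partial\D^n$, be a family. Choose compatible almost complex structures $J_t$ that make $C_t$ holomorphic and equal the product structure on a fixed neighborhood of $Z$. Extend $J_t$ over $t\in\D^n$, keeping the latter property. For $t\in\D^n$, let $C_t$ be the $J_t$-sphere through $x$ given by Theorem \ref{thm:spheres}. By uniqueness, this extends the given family.

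By positivity of intersections, $C_t$ misses $\{p_i\}\times\NS^2$ for $i<k$. For the same reason, it meets $\NS^2\times\{w\}$ exactly once, transversely, for all $w$ near $q$. Take holomorphic coordinates $(z,w)$ centered at $x$. There are $\eta,R>0$, independent of $t$, such that the part of $C_t$ in $\NS^2\times\{|w|\leq\eta\}$ is a graph
\[
z=u_t(w),\qquad u_t\text{ holomorphic},\qquad |u_t(w)|\leq R|w|.
\]
Shrinking $\eta$, we may assume that $u_t\equiv0$ for $t\in\partial\D^n$, and that the disk $\{|z|\leq R\eta\}$ contains no $p_i$ with $i<k$.

It remains to make these spheres standard near $x$. Given $\varepsilon>0$, choose a function $\beta(w)\in[0,1]$ that vanishes near $0$, equals $1$ near $|w|=\eta$, and satisfies $|w|\,|d\beta|\leq\varepsilon$. Replace $u_t$ by $v_t=\beta u_t$, so that $|\bar\partial v_t|\leq R\varepsilon$. Let $\sigma_1,\sigma_2>0$ be the densities of the two area forms. The symplectic form restricts to the graph of $v_t$ with density
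\[
\sigma_2(w)+\sigma_1(v_t(w))\big(|\partial v_t|^2-|\bar\partial v_t|^2\big),
\]
which is positive for small $\varepsilon$. The modified spheres lie in $\cS$, and nothing has changed over $\partial\D^n$. Thus $\cS$ is weakly contractible.
\end{proof}

\section{Eliashberg--Polterovich's Theorem}\label{sec:EP}

\subsection{Lagrangian planes in a standard neighborhood}

\begin{theorem}[Eliashberg--Polterovich \cite{EP}]\label{thm:EP}
A Lagrangian plane in $\R^4$ that coincides with a linear Lagrangian plane outside a compact set is the image of that linear plane under a compactly supported Hamiltonian isotopy.
\end{theorem}

We need a version with parameters, inside an arbitrary standard neighborhood. For $\R^4$ itself this version also goes back to \cite{EP}. We deduce it from the statements above.

\begin{corollary}\label{cor:local}
Let $L_0\subseteq T^*\R^2$ be the zero section, and let $N_0\subseteq T^*\R^2$ be an open neighborhood of $L_0$ that is star-shaped in each fiber. Then $\Emb(L_0,N_0)$ is weakly contractible.
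\end{corollary}

\begin{proof}
First let $N_0=T^*\R^2=\R^4$. The space $\Emb(L_0,\R^4)$ is path-connected, by Theorem \ref{thm:EP} and the connectedness of $\Diff_c(\R^2)$. A linear symplectomorphism takes $L_0$ to a cotangent fiber, so
\[
\R^4\setminus L_0\cong T^*(\R^2\setminus\{0\})\cong T^*\NS^1\times\C.
\]
By Theorems \ref{thm:ball} and \ref{thm:subcritical}, the groups $\Symp_c(\R^4)$ and $\Symp_c(\R^4\setminus L_0)$ are weakly contractible. The exact sequence of Lemma \ref{lem:fibration} gives the claim.

In general, compose embeddings with the scaling $(q,p)\mapsto(q,sp)$, $s\in(0,1]$. This preserves both $\Emb(L_0,N_0)$ and $\Emb(L_0,T^*\R^2)$. For small $s$, it moves any given compact family in the second space into the first. So the two spaces are weakly homotopy equivalent.
\end{proof}

\section{The Microfibration Method}\label{sec:micro}

\subsection{Weiss's lemma}

A map $p:E\to B$ is a \emph{Serre microfibration} if every homotopy $\D^n\times[0,1]\to B$, together with a lift over $\D^n\times\{0\}$, admits an extension of that lift over $\D^n\times[0,\varepsilon]$ for some $\varepsilon>0$.

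\begin{lemma}[{Weiss \cite[Lemma 2.2]{Weiss}}]\label{lem:weiss}
A Serre microfibration with weakly contractible fibers is a Serre fibration, and hence a weak homotopy equivalence.
\end{lemma}

\subsection{The method}

In \cite{FMP}, this lemma is applied to the space of pairs consisting of an embedding and a nearby deformation of it into the special class. We apply it to pairs consisting of a homeomorphism and a nearby symplectomorphism. The formal part of the argument is as follows.

\begin{proposition}\label{prop:method}
Let $B$ and $E$ be spaces and let $\cX\subseteq B\times E$. Assume that:
\begin{itemize}
\item[(i)] For every $b\in B$, the slice $\cX_b=\{e\in E:(b,e)\in\cX\}$ is weakly contractible.
\item[(ii)] For every map $e:\D^n\to E$, the set $\{(b,t):(b,e_t)\in\cX\}$ is open in $B\times\D^n$.
\end{itemize}
Then the projection $\cX\to B$ is a weak homotopy equivalence.
\end{proposition}

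\begin{proof}
Let $b_{t,s}$ be a homotopy in $B$, and let $(b_{t,0},e_t)\in\cX$ be a lift at time $0$. By (ii), the set of pairs $(t,s)$ with $(b_{t,s},e_t)\in\cX$ is open. It contains $\D^n\times\{0\}$, so it contains some $\D^n\times[0,\varepsilon]$. Thus the projection is a Serre microfibration, and Lemma \ref{lem:weiss} applies by (i).
\end{proof}

\section{Spaces of cocores in a Weinstein $4$-manifold}\label{sec:cocores}

\subsection{Proof of Theorem \ref{thm:cocores}}

By Lemma \ref{lem:fibration}, restriction to $L$ is a fibration
\[
r:\Symp_c(\hW)\longrightarrow\Emb(L,\hW).
\]
Its fiber over the inclusion is weakly homotopy equivalent to
\[
\Symp_c(\hW\setminus L)\cong\Symp_c(F\times\C),
\]
which is weakly contractible by Theorem \ref{thm:subcritical}. Every non-empty fiber is a coset of this one, and the image of a fibration is a union of path components. This proves (i).

Since the $N_i$ are pairwise disjoint, the product
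\[
P=\Emb(L_1,N_1)\times\dots\times\Emb(L_m,N_m)
\]
is a subspace of $\Emb(L,\hW)$, and $\cU(N)=r^{-1}(P)$. By Corollary \ref{cor:local}, $P$ is weakly contractible. It contains the inclusion, so it lies in the image of $r$. Hence $\cU(N)\to P$ is a fibration with weakly contractible base and fibers. This proves (ii).\qed

\section{Symplectic homeomorphisms}\label{sec:homeo}

\subsection{The symplectomorphisms near a symplectic homeomorphism}

Fix a cocore system $L$, using Lemma \ref{lem:system}. By the Weinstein neighborhood theorem, there are positive functions $r_i$ on $L_i$ such that the disk bundles $\{|p|\leq r_i(q)\}\subseteq T^*L_i$ embed symplectically in $\hW$ as pairwise disjoint closed neighborhoods of the $L_i$. For $0<a\leq1$, let $N_i^a$ be the image of $\{|p|<a\,r_i(q)\}$. Then $N^a=(N_1^a,\dots,N_m^a)$ is a collection of pairwise disjoint standard neighborhoods.

If $a<b\leq1$, the compact sets $\overline{N_i^a}\cap W$ and $W\setminus N_i^b$ are disjoint. So there is $\delta(a,b)>0$ such that
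\begin{equation}\label{eq:nested}
g\in\CSymp(W),\quad d(g,\Id)<\delta(a,b)\quad\Longrightarrow\quad g(N_i^a)\subseteq N_i^b\ \text{ for all }i.
\end{equation}
Here we use that $g$ preserves $W$ and is the identity on $\hW\setminus W$.

We now define
\[
\cX=\big\{(h,\varphi)\in\CSymp(W)\times\Symp_c(\hW):\ \varphi(L_i)\subseteq h(N_i^1)\text{ for all }i\big\}.
\]

\begin{lemma}\label{lem:slice}
For every $h\in\CSymp(W)$, the slice $\cX_h$ is weakly contractible.
\end{lemma}

\begin{proof}
Let $\varphi_t\in\cX_h$, $t\in\partial\D^n$, be a family; we allow $n=0$, in which case it is empty. The maps $h^{-1}\varphi_t$ are the identity outside a common compact set, and they send $L_i$ into $N_i^1$. By compactness, there is $a<1$ such that
\[
h^{-1}\varphi_t(L_i)\subseteq N_i^a\qquad\text{for all $t$ and $i$.}
\]
Choose $b\in(a,1)$. By definition, $\Symp(W)$ is dense in the topological group $\CSymp(W)$. So there is $\psi\in\Symp(W)$ with
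\[
d(\psi^{-1}h,\Id)<\delta(a,b)\qquad\text{and}\qquad d(h^{-1}\psi,\Id)<\delta(b,1).
\]
By \eqref{eq:nested}, the first inequality gives
\[
\psi^{-1}\varphi_t(L_i)=(\psi^{-1}h)(h^{-1}\varphi_t)(L_i)\subseteq N_i^b.
\]
Thus the family lies in $\psi\cdot\cU(N^b)$. The second inequality gives $\psi(N_i^b)\subseteq h(N_i^1)$, so $\psi\cdot\cU(N^b)\subseteq\cX_h$.

By Theorem \ref{thm:cocores}(ii), the space $\psi\cdot\cU(N^b)$ is weakly contractible. Hence the family extends over $\D^n$ inside $\cX_h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We apply Proposition \ref{prop:method} to $\cX$. Condition (i) is Lemma \ref{lem:slice}. To check (ii), let $\varphi_t$, $t\in\D^n$, be a family in $\Symp_c(\hW)$, and let $Q$ be a compact set containing $W$ and all the supports. For every $h$, the map $h^{-1}\varphi_t$ is the identity outside $Q$. Hence $(h,\varphi_t)\in\cX$ if and only if
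\[
h^{-1}\varphi_t(L_i\cap Q)\subseteq N_i^1\qquad\text{for all }i.
\]
This condition is open in $(h,t)$, because $L_i\cap Q$ is compact and $N_i^1$ is open. Therefore the first projection $p_1:\cX\to\CSymp(W)$ is a weak homotopy equivalence.

Let $p_2:\cX\to\Symp_c(\hW)$ be the second projection, and consider the continuous map
\[
\Delta:\Symp(W)\longrightarrow\cX,\qquad\varphi\longmapsto(\varphi,\varphi).
\]
We have $p_1\Delta=j$. The composition $p_2\Delta$ is the inclusion $\Symp(W)\to\Symp_c(\hW)$, which is a weak homotopy equivalence by Lemma \ref{lem:liouville}. So
\[
(p_2\Delta)^{-1}\circ p_2\circ p_1^{-1}
\]
is a left inverse of $j$ in the weak homotopy category. All the maps preserve the base points $\Id$ and $(\Id,\Id)$, and the statements on homotopy and homology groups follow.\qed

\subsection{Small families and mapping classes}

\begin{proof}[Proof of Theorem \ref{thm:small}]
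Take $\delta=\delta(\frac12,1)$. By \eqref{eq:nested}, the family lies in $\cU(N^1)$. This space contains $\Id$ and is weakly contractible by Theorem \ref{thm:cocores}(ii). So the family is homotopic to the constant map $\Id$ in $\Symp_c(\hW)$. By Lemma \ref{lem:liouville}, the same holds in $\Symp(W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:components}]
Since $W$ has the homotopy type of a $2$-complex, we have $H^1_c(\Int W;\R)\cong H_3(W;\R)=0$. Thus every compactly supported symplectic isotopy is generated by a compactly supported Hamiltonian, and $\Ham(W)$ is the identity component. By Theorem \ref{thm:small}, it contains a $C^0$-neighborhood of the identity in $\Symp(W)$. An open subgroup of a topological group is also closed, which proves (i).

Given $h\in\CSymp(W)$, choose an open neighborhood $O$ of $h$ such that $d(g^{-1}g',\Id)<\delta$ for all $g,g'\in O$. The set $O\cap\Symp(W)$ is non-empty, and all its elements have the same mapping class. Call this class $\rho(h)$. The map $\rho$ is well defined and locally constant, and it extends the quotient map. It is a homomorphism on a dense subgroup, hence everywhere. This proves (ii).

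The kernel of $\rho$ is open and closed, so $\ker\rho\cap\Symp(W)=\Ham(W)$ is dense in it. Hence $\ker\rho=\CHam(W)$. This group is connected, being the closure of a path-connected set. As it is also open and closed, it is the connected component of the identity. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
We may assume that the metric is compatible with the symplectic form. Then $\|A^{-1}\|=\|A\|$ for every linear symplectic map $A$ between tangent spaces. So the symplectomorphisms with $\|d\varphi\|\leq C$ are uniformly Lipschitz, together with their inverses. By the Arzel\`a--Ascoli theorem, they form a relatively compact subset of $\CSymp(W)$. The locally constant map $\rho$ takes finitely many values on it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Let $\psi_n\to\psi$ uniformly, with $\psi_n$ in the identity component. Then $\varphi_n=\psi_n^{-1}\psi$ has the same mapping class as $\psi$ and converges uniformly to $\Id$. Let $\theta$ be a symplectomorphism supported in $\Int W$. For large $n$, the commutator $\varphi_n\theta\varphi_n^{-1}\theta^{-1}$ is supported in $\Int W$, and these commutators converge uniformly to $\Id$. By Theorem \ref{thm:small}, they are eventually isotopic to the identity in $\Symp(W)$, and hence in $\Symp(M)$.
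\end{proof}

\section{Cotangent bundles of surfaces}\label{sec:cotangent}

\subsection{Lifting to coverings}

The complement of a disk bundle in $T^*\Sigma$ is connected, and its fundamental group surjects onto $\pi_1(\Sigma)$. Thus every $\varphi\in\Symp_c(T^*\Sigma)$ acts trivially on the fundamental group. For every covering $\Sigma'\to\Sigma$, it has a unique lift to $T^*\Sigma'$ that is the identity outside a disk bundle. These lifts are compatible with intermediate coverings and continuous in families. For a finite covering they are compactly supported.

\subsection{Proof of Theorem \ref{thm:virtual}}

Let $\widetilde\varphi_t$ be the lift of the family to the cotangent bundle of the universal covering $\widetilde\Sigma\cong\R^2$, and fix $\widetilde x\in\widetilde\Sigma$. The maps $\widetilde\varphi_t$ are the identity on the fiber $T^*_{\widetilde x}\widetilde\Sigma$ outside a compact set. Since $K$ is compact, there is a relatively compact open disk $D\ni\widetilde x$ with
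\[
\widetilde\varphi_t\big(T^*_{\widetilde x}\widetilde\Sigma\big)\subseteq T^*D\qquad\text{for all }t\in K.
\]
Only finitely many deck transformations $\gamma$ satisfy $\gamma D\cap D\neq\emptyset$. Surface groups are residually finite, so $D$ projects injectively to some finite covering $\Sigma'$. We regard $D$ as a subset of $\Sigma'$, and write $x'$ for the image of $\widetilde x$.

Choose a Morse function on $\Sigma'$ whose only local maximum is $x'$. It defines a Weinstein structure on $T^*\Sigma'$ with a single critical point of index $2$, whose unstable manifold is the fiber $L=T^*_{x'}\Sigma'$; see \cite[Chapter 11]{CE}. By Lemma \ref{lem:system}, $L$ is a cocore system.

The pair $(T^*D,L)$ is symplectomorphic to $\R^4$ with a linear Lagrangian plane. Hence $N=T^*D$ is a standard neighborhood of $L$. The lift of the family to $T^*\Sigma'$ lies in $\cU(N)$, so it is homotopic to the constant map $\Id$ by Theorem \ref{thm:cocores}(ii). The last sentence of the theorem follows because $H^1_c(T^*\Sigma';\R)=0$.\qed

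\end{document}
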